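\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem,style=definition]{definition}

\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\Enum}{\textsf{Enum}}
\newcommand{\Repair}{\textsf{Repair}}
\newcommand{\Extract}{\textsf{Extract}}
\newcommand{\Scan}{\textsf{Scan}}
\newcommand{\Find}{\textsf{Find}}
\newcommand{\dold}{d^{\circ}}

\title{A Nearly Linear Time Algorithm for the $k$ Shortest Simple Paths in Undirected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{$k$ shortest simple paths problem} ($k$-SSP) asks for the $k$ shortest paths without repeated vertices between two given vertices of a weighted graph. For undirected graphs with $n$ vertices and $m$ edges, Katoh, Ibaraki, and Mine solved it in $O(k(m+n\log n))$ time in 1982, and the cost per path has stayed at least linear in $m$ since then. We give an exact Las Vegas algorithm with expected running time $\tilde{O}((m+k)\log(nW))$\footnote{$\tilde{O}(\cdot)$ hides factors polylogarithmic in $n$, $k$, and $\log W$.} for integer weights in $[0,W]$. Each path is reported by its length and a handle, from which its edges can be listed in $O(\log n)$ time each. For polynomially bounded weights the running time is optimal up to polylogarithmic factors, and within such factors it matches Eppstein's bound for paths that may repeat vertices. We also list all $K$ simple $s$-$t$ paths of length at most a given threshold in expected time $O((m+K\log K)\log^4 n)$, for arbitrary nonnegative real weights.
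\end{abstract}

\section{Introduction}
\subsection{Background and Our Result}

A shortest path is often only the first candidate for a route. It may violate a constraint that the edge weights do not express, and then one needs the second best path, the third, and so on. Given a weighted graph $G$, two vertices $s,t$, and an integer $k$, the \emph{$k$ shortest simple paths problem} ($k$-SSP) asks for the $k$ shortest $s$-$t$ paths that visit no vertex twice. It has been studied since the 1960s; see~\cite{Epp14} for its history and applications.

If vertices may be repeated, Eppstein's algorithm~\cite{Epp98} finds an implicit representation of the $k$ best paths in $O(m+n\log n+k)$ time. For simple paths in general graphs, the known bounds multiply $k$ by the size of the graph (Table~\ref{table:known}). In undirected graphs, the algorithm of Katoh, Ibaraki, and Mine~\cite{KIM82} spends a constant number of single-source shortest path computations on every path. Eppstein and Kurz~\cite{EK17} pointed out this gap and obtained logarithmic time per path for graphs of bounded treewidth. As far as we know, it has been open whether general undirected graphs admit even $o(m)$ time per path. We show that polylogarithmic amortized time suffices.

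\begin{restatable}{theorem}{thmMain}\label{thm:main}
Given an undirected graph $G$ with integer edge weights in $[0,W]$, vertices $s\neq t$, and an integer $k\ge 1$, a Las Vegas algorithm outputs the $k$ shortest simple $s$-$t$ paths (all of them, if there are fewer) in nondecreasing order of length. Its expected running time is $O((m+k\log k)\log^4 n\cdot J\log J)$, where $J=\log(2nWk)$.
\end{restatable}

As in~\cite{Epp98}, the output has to be implicit, because $k$ paths can have $\Omega(kn)$ edges in total. We output the length of each path and a handle from which its edges can be listed in $O(\log n)$ time per edge. Theorem~\ref{thm:main} is derived from the following result on the length-bounded version of the problem, which improves the $O(K(m+n\log n))$ running time of Rizzi, Sacomoto, and Sagot~\cite{RSS14}.

\begin{theorem}\label{thm:threshold}
Given an undirected graph $G$ with nonnegative real edge weights, vertices $s\ne t$, and a number $L$ not less than the $s$-$t$ distance, a Las Vegas algorithm outputs all simple $s$-$t$ paths of length at most $L$ in expected time $O((m+K\log K)\log^4 n)$, where $K$ is their number.
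\end{theorem}

\begin{table}[t]
\caption{Results on listing $s$-$t$ paths. In the column ``input'', the first letter is D (directed) or U (undirected), and the second symbol is U (unweighted) or $+$ (weighted). $K$ is the number of paths of length at most $L$.}
\label{table:known}
\centering\small
\begin{tabular}{ccccc}
\hline
ref & problem & input & apx. & time\\
\hline
\cite{Epp98} & $k$ shortest walks & D/$+$ & 1 & $O(m+n\log n+k)$\\
\cite{Law72,Yen71} & $k$-SSP & D/$+$ & 1 & $O(kn(m+n\log n))$\\
\cite{HT26,RZ12} & $k$-SSP & D/U & 1 & $\tilde{O}(km\sqrt n)$\\
\cite{Ber10} & $k$-SSP & D/$+$ & $1+\epsilon$ & $\tilde{O}(km\log(nW)/\epsilon)$\\
\cite{KIM82} & $k$-SSP & U/$+$ & 1 & $O(k(m+n\log n))$\\
\cite{EK17} & $k$-SSP & bounded treewidth & 1 & $\tilde{O}(n+k)$\\
\cite{RSS14} & length at most $L$ & U/$+$ & 1 & $O(K(m+n\log n))$\\
\textbf{This paper} & $k$-SSP & U/$+$ & 1 & $\tilde{O}((m+k)\log(nW))$\\
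\textbf{This paper} & length at most $L$ & U/$+$ & 1 & $O((m+K\log K)\log^4 n)$\\
\hline
\end{tabular}
\end{table}

Our starting point is the construction of approximate distance sensitivity oracles by Harada, Kitamura, Izumi, and Masuzawa~\cite{HKIM24}. Its key idea is to run Bernstein's \emph{progressive Dijkstra}~\cite{Ber10} inside the divide-and-conquer of~\cite{CM20,GV12}. All subproblems along one path share a single Dijkstra computation, which revisits a vertex only when the visit can be paid for. The remaining work is passed to smaller graphs, in which shortcut edges stand for the omitted parts.

We apply this scheme to the tree of prefixes of the paths to be listed. Two of its components have to be replaced. First, the progressive Dijkstra pays for a visit by a $(1+\epsilon)$-factor change of a distance, which is of no use to an exact algorithm. We show that in an undirected graph a visit can instead be paid for by a \emph{witness}, a simple path that belongs to the output. Second, the tree of prefixes is not known in advance, so we cannot split it at a centroid. We construct the graph of a subproblem in time nearly proportional to the \emph{number of its solutions}, and balance the recursion by letting two such constructions race. No theorem of~\cite{Ber10,HKIM24} is needed in our proofs.

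\subsection{Related Work}

Partitioning paths by their prefixes goes back to Yen~\cite{Yen71} and Lawler~\cite{Law72}. Carlyle and Wood~\cite{CW05} solve $k$-SSP by a binary search on a length threshold, as we do. Their algorithm and that of~\cite{RSS14} use linear space, which we do not attempt. Without a length bound, Birmel\'e et al.~\cite{BFG13} list all simple $s$-$t$ paths of an undirected graph in time linear in the input and the explicit output. Their amortization uses the fact that each ear of a biconnected graph contributes a new path, and Lemma~\ref{lma:extract} contains a weighted analogue of this fact. In weighted directed graphs, already the case $k=2$ is subcubic equivalent to all-pairs shortest paths~\cite{VW18}.

Several of our ingredients have known antecedents. Repairing a shortest path tree by moving whole subtrees is the ball-and-string method of Narv\'aez, Siu, and Tzeng~\cite{NST01}. The search of Section~\ref{subsec:extract} is a local and truncated relative of the labeling algorithm of Suurballe and Tarjan~\cite{SuT84} for pairs of disjoint paths. Shrinking and balancing the subproblems of an enumeration is a general principle of Uno~\cite{Uno99}. We also use random ranks as in skip lists~\cite{Pug90} and a variant of the isolation lemma~\cite{MVV87}.

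\section{Preliminary}

The input graph $G$ is simple and connected, with $n$ vertices, $m$ edges, and weights $w\geq 0$. From now on, ``path'' means simple path, $w(P)$ is the length of a path $P$, and $P[a,b]$ is its subpath between $a$ and $b$. Logarithms are to base 2. Additions, subtractions, and comparisons of lengths take constant time; in Theorem~\ref{thm:main} these numbers have $O(J)$ bits. The threshold $L$ is fixed until Section~\ref{sec:whole}.

We work with multigraphs whose edges stand for paths of $G$. The weight of such an edge is the length of its path. Paths in different multigraphs are compared through their expansions in $G$.

\begin{definition}[Instance]
An \emph{instance} $(Q,H)$ consists of a path $Q$ of $G$ from $s$ to a vertex $z$, called the \emph{tip}, and a connected multigraph $H$ with $z,t\in V(H)\subseteq V(G)$. The edges of $H$ stand for edge-disjoint paths of $G$ that form a subdivision of $H$, and this subdivision meets $Q$ only in $z$. A \emph{solution} is a path of length at most $L$ that consists of $Q$ followed by a $z$-$t$ path of $H$.
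\end{definition}

The edges of $H$ incident to $z$ are the \emph{tip edges}. For a set $B$ of tip edges, $\Sol(B)$ is the set of solutions that continue from $z$ with an edge of $B$.

We maintain a shortest path tree $T$ rooted at $t$, at some times for $H$ and at others for $H-z$. The \emph{root path} of $v$ is the path from $v$ to $t$ in $T$, and the \emph{depth} $d(v)$ is its length. Every vertex is its own ancestor, and $T_c$ is the set of descendants of $c$. An edge \emph{leaves} a vertex set if exactly one of its endpoints is in the set. For an edge $e=(a,b)$ of the graph spanned by $T$, let
\[
\kappa(e)=d(a)+w(e)+d(b).
\]
Since the graph is undirected, $|d(a)-d(b)|\le w(e)$, and hence $\kappa(e)\ge 2\max\{d(a),d(b)\}$.

\section{Technical Outline}\label{sec:outline}

The procedure \Enum{} (Algorithm~\ref{alg:enum}) takes an instance that has at least one solution. It extends $Q$ edge by edge until $Q$ is a solution, and hands all other solutions to recursive calls. A \emph{run} is one execution of \Enum{} without its recursive calls, and a \emph{step} is one iteration of its outer loop.

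\begin{algorithm}[t]
\caption{$\Enum(Q,H)$}\label{alg:enum}
\begin{algorithmic}[1]
\State Compute a shortest path tree $T$ of $H$, and store all non-tree edges as loose edges
\While{the tip $z$ is not $t$}
  \State \Repair \Comment{$T$ becomes a shortest path tree of $H-z$}
  \State $B\gets\{\text{tip edges } q=(z,v) : w(Q)+w(q)+d(v)\le L\}$ \label{ln:B}
  \While{$|B|>1$}
    \State Split $B$ into two halves $B_1$ and $B_2$
    \State Run $\Extract(B_1)$ and $\Extract(B_2)$ with budgets $1,2,4,\dots$ until one of them finishes
    \State For the half $B_i$ that finished, build $H_{B_i}$ and call $\Enum(Q,H_{B_i})$
    \State $B\gets B\setminus B_i$
  \EndWhile
  \State Delete $z$ from $H$, and append the only edge of $B$ to $Q$
\EndWhile
\State Output $Q$
\end{algorithmic}
\end{algorithm}

A step first turns the tree of $H$ into a tree of $H-z$. After that, $B$ is exactly the set of tip edges that some solution uses. The step then splits off subsets of $B$ until one edge remains. For a subset $B'$, the search \Extract{} yields a small graph $H_{B'}$ whose solution set is $\Sol(B')$.

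A run thus partitions its solutions into \emph{classes}: the solution sets of its recursive calls, and the singleton that it outputs itself. The \emph{excess} of the run is the number of its solutions minus the size of its largest class. We will make the cost of a run nearly linear in the size of its graph plus its excess. The excesses of all runs add up to at most $K\log K$.

\subsection{Storing Non-tree Edges}\label{subsec:store}

We store each non-tree edge in one of two ways. A \emph{loose} edge is stored together with the tree path between its endpoints, and it has to be taken out before that path is cut. A \emph{bundle} is a set of edges that can stay in place while a subtree moves. Each edge $e=(u,v)$ of a bundle has a \emph{tail} $u$, a \emph{head} $v$, and a number $\sigma(e)$ called its \emph{slack}. A bundle is \emph{at rest} with root $\rho$ if all its tails are in $T_\rho$, all its heads are outside $T_\rho$, and $\sigma(e)=w(e)+d(v)-d(u)$ for all its edges. To \emph{dissolve} a set of bundled edges is to make them loose.

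\begin{restatable}{lemma}{lmaStore}\label{lma:store}
A weighted rooted forest on at most $n$ vertices, with at most $m$ stored edges and $O(\log n)$ bundles, can be maintained under the following operations in $O(\log^3 n)$ expected amortized time each. The answers do not depend on the random bits.
\begin{enumerate}
\item Link a root below a vertex of another tree, or cut off a subtree that no loose edge leaves. Compute a depth, a lowest common ancestor, or the relative preorder of two vertices. Mark or unmark a vertex, or test whether a subtree contains a marked vertex.
\item Store or unstore an edge, either in a bundle or, if its endpoints are in one tree, as a loose edge.
\item Return a loose edge that leaves a given subtree, if there is one.
\item For a bundle and a subtree, count the tails and the heads in the subtree, and return an edge of minimum slack among those with a tail there. Add a number to all slacks of a bundle.
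\item $\Find(c,\tau)$, provided that all stored edges have their endpoints in $T$ and all bundles are at rest: return a pair $(c',e)$ such that $c'$ is an ancestor of $c$, $e$ is a stored edge leaving $T_{c'}$, and $\kappa(e)-2d(c')\le\tau$, with $c'$ as close to $c$ as possible, or report that there is none.
\end{enumerate}
\end{restatable}

We measure costs by the number of these \emph{operations}.

\subsection{Progressive Repair of the Tree}\label{subsec:repair}

When $z$ is removed, only the vertices of $S=T_z$ lose their root paths. The procedure \Repair{} (Algorithm~\ref{alg:repair}) reconnects them by a Dijkstra search on the \emph{increase} of the distance. Let $\dold$ denote the depths before the call. Initially the vertices outside $S$ are \emph{settled} and those of $S\setminus\{z\}$ are \emph{unsettled}. The settled vertices form the tree of $t$, and the unsettled ones remain in the tree of $z$.

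The \emph{frontier} $\Gamma$ is a bundle that holds the edges between the two kinds of vertices. A frontier edge $e=(u,v)$ has an unsettled tail $u$, a settled head $v$, and slack $\sigma(e)=w(e)+d(v)-\dold(u)$.

\begin{definition}[Witness]
Let $e=(u,v)$ join an unsettled vertex $u$ to a settled vertex $v$. The \emph{witness} of $e$ consists of $Q$, the tree path from $z$ down to $u$, the edge $e$, and the root path of $v$.
\end{definition}

The two tree paths lie in different trees, so the witness is a simple path. Its length is $w(Q)+\dold(u)-\dold(z)+w(e)+d(v)$. The subroutine $\Scan(e)$ \emph{accepts} $e$ into $\Gamma$ if this length is at most $L$, and otherwise deletes $e$ from $H$. Deletion is safe because the witness turns out to be a shortest continuation of $Q$ through $e$, in either direction. Hence every scan either shrinks the graph or exhibits a solution.

\begin{algorithm}[t]
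\caption{\Repair}\label{alg:repair}
\begin{algorithmic}[1]
\State $S\gets T_z$; let $\Gamma$ be the bundle labeled $(z,w(Q))$, or an empty bundle if there is none \label{ln:reuse}
\State Dissolve every other bundle that has an endpoint in $S$ \label{ln:touch}
\State Unstore all non-tree tip edges, including those in $\Gamma$ \label{ln:tip}
\State Unstore and \Scan{} every loose edge leaving $S$; cut $z$ from its parent \label{ln:first}
\While{$\Gamma\neq\emptyset$}
  \State Remove from $\Gamma$ an edge $e=(u,v)$ of minimum slack \label{ln:min}
  \State Let $A$ be the subtree of $u$, and let $e'$ be the edge from $u$ to its parent $p$
  \State Unstore the set $X$ of loose edges leaving $A$; cut $e'$
  \If{$X=\emptyset$ and $A$ contains no tail of $\Gamma$ and no neighbor of $z$} \Comment{contraction}
    \State Replace $e'$ and $e$ by their concatenation $(p,v)$, add it to $\Gamma$, and delete $A$ from $H$
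  \Else \Comment{pivot}
    \State Move the edges of $\Gamma$ with tails in $A$, if any, to a new \emph{group} with root $u$
    \State Link $u$ below $v$ by $e$; the vertices of $A$ become settled
    \State \Scan{} every edge of $X$; if $p\ne z$, add $e'$ to $\Gamma$
  \EndIf
\EndWhile
\State Delete the remaining unsettled vertices from $H$
\If{a group has been formed}
  \State Keep a largest group $g$ as a bundle, and dissolve the other groups of this step \label{ln:keep}
  \State Label the bundle $(\rho,\ w(Q)+\dold(\rho)-\dold(z))$, where $\rho$ is the root of $g$
  \State Dissolve every other bundle with at most $2|g|$ edges \label{ln:evict}
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{restatable}{lemma}{lmaRepair}\label{lma:repair}
\Repair{} does not change the set of solutions. When it returns, $T$ is a shortest path tree of $H-z$, the stored edges are exactly the non-tree edges of $H-z$, and there are $O(\log n)$ bundles, all at rest.
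\end{restatable}

The difficulty is that one solution can be a witness many times. This happens in two ways. Within a step, the search can climb a tree path and reverse it edge by edge, always with the same witness. Contractions pay for this. Across steps, the tip can follow the descending part of many witnesses, so that the same edges return to the frontier again and again. Such edges return together, as a group, when the tip reaches the root of the group. We therefore keep the largest group as a bundle and reuse it without scanning. Line~\ref{ln:evict} keeps the number of bundles logarithmic. The following lemma is the main technical step.

\begin{restatable}{lemma}{lmaCost}\label{lma:cost}
In a run with excess $x$ that starts with a graph of $m_H$ edges, all calls of \Repair{} together take $O((m_H+x)\log n)$ operations.
\end{restatable}

\subsection{Construction of \texorpdfstring{$H_{B'}$}{the Sub-instances}}\label{subsec:extract}

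Let $T$ be the tree of $H-z$, and let $\emptyset\ne B'\subseteq B$. Suppose that a solution of length at most $F$ passes through a vertex $c$, and that a non-tree edge $e$ not on this solution leaves $T_c$. Follow the root paths of both endpoints of $e$ until they meet the solution. This gives an ear, and rerouting along it gives a path of length at most $F+\kappa(e)-2d(c)$. The search \Extract{} (Algorithm~\ref{alg:extract}) \emph{selects} the edges that can be reached by repeating this move within the threshold. It never visits the rest of the graph, because \Find{} jumps to the next ancestor at which a move is possible.

\begin{algorithm}[t]
\caption{$\Extract(B')$}\label{alg:extract}
\begin{algorithmic}[1]
\State For each $q=(z,v)\in B'$, push $(v,\ w(Q)+w(q)+d(v))$ into an initially empty queue
\While{the queue is not empty}
  \State Pop an entry $(c,F)$ of minimum \emph{priority} $F-2d(c)$
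  \If{$c$ has not been processed}
    \State Declare $c$ processed, and set $F(c)\gets F$
    \While{$\Find(c,L-F)$ returns a pair of the form $(c,e)$}
      \State Select and unstore $e$
      \State Push $(a,\ F+\kappa(e)-2d(c))$ for both endpoints $a$ of $e$ \label{ln:ear}
    \EndWhile
    \State If the last \Find{} returned a pair $(c',e)$, push $(c',F)$ \label{ln:jump}
  \EndIf
\EndWhile
\State Store the selected edges again as they were (also if the search is aborted)
\end{algorithmic}
\end{algorithm}

The graph $H_{B'}$ is built as follows.
\begin{enumerate}
\item Let $Y$ consist of $t$, the endpoints of the selected edges, and the endpoints other than $z$ of the edges of $B'$. Let $Y^*$ be the closure of $Y$ under lowest common ancestors.
\item Take the vertex set $Y^*\cup\{z\}$, the edges of $B'$, and the selected edges.
\item For each $y\in Y^*\setminus\{t\}$, add a shortcut edge that stands for the tree path from $y$ to its nearest proper ancestor in $Y^*$.
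\end{enumerate}

\begin{restatable}{lemma}{lmaExtract}\label{lma:extract}
Let $r$ be $|B'|$ plus the number of edges selected by $\Extract(B')$. Then $r\le|\Sol(B')|$, and the search takes $\Theta(r)$ operations, counting queue accesses. The graph $H_{B'}$ has $O(r)$ edges and can be built with $O(r\log n)$ operations. The solution set of $(Q,H_{B'})$ is $\Sol(B')$.
\end{restatable}

\section{Whole Algorithm and Choice of the Threshold}\label{sec:whole}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
We call \Enum{} with the trivial path at $s$ and $H=G$. By Lemmas~\ref{lma:repair} and~\ref{lma:extract}, the classes of each run are nonempty and partition its solutions. Hence every solution is output exactly once. Every graph that arises has at most $n$ vertices and $m$ edges, since its subdivision is a subgraph of $G$.

Consider a run with excess $x$, and let $C_1,\dots,C_p$ be its classes in order of creation. In the race that creates $C_h$, the two halves have solution sets $C_h$ and $C_{h+1}\cup\dots\cup C_p$. Budgets are counted in operations. By Lemma~\ref{lma:extract}, both the cost of the race and the size of the resulting graph are $O(x_h)$, where
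\[
x_h=\min\Bigl\{|C_h|,\ \sum_{l>h}|C_l|\Bigr\}.
\]
Using the second term for a largest class and the first term for all others gives $\sum_h x_h\le 2x$. Computing and halving the sets $B$ takes $O(m_H)$ operations in total. With Lemma~\ref{lma:cost}, the run takes $O((m_H+x)\log n)$ operations, and the graphs of its recursive calls have $O(x)$ edges in total.

A solution contributes to the excess of a run only if its class contains at most half of the solutions of the run. This happens at most $\log K$ times to each solution, so the excesses sum to at most $K\log K$. The total number of operations is therefore $O((m+K\log K)\log n)$. The sequence of operations does not depend on the random bits, so Lemma~\ref{lma:store} gives the time bound.

It remains to describe the handles. Prefixes are linked lists that share their initial parts. An edge made by a contraction points to its two constituents. In each run, every vertex records its successive parent edges with their step numbers; the parent changes at most once per step. A shortcut edge records its endpoints, its run, and its step, so its tree path can be recovered with one binary search per edge. If that path is a single edge, we use the edge itself in place of a shortcut. Every composite edge then has at least two constituents, and expanding a path takes $O(\log n)$ time per edge of $G$.
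\end{proof}

For Theorem~\ref{thm:main} we need a threshold with about $k$ solutions. Ties may prevent such a threshold from existing, so we first perturb the weights. We then perform a binary search on $L$, aborting every call that takes too long. The details are in Appendix~\ref{app:main}.

\section{Concluding Remarks}

We have shown that the $k$ shortest simple paths of an undirected graph can be found exactly in $\tilde{O}((m+k)\log(nW))$ expected time. The following questions remain.
\begin{itemize}
\item Theorem~\ref{thm:threshold} holds for real weights, but the binary search does not. Can $k$-SSP be solved in $\tilde O(m+k)$ time for real weights?
\item Randomness is used for the ranks in Lemma~\ref{lma:store} and for breaking ties. Is there a deterministic algorithm with a similar running time?
\item How many of the logarithmic factors are necessary?
\end{itemize}

\appendix

\section{Analysis of the Progressive Repair}

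Line numbers in this section refer to Algorithm~\ref{alg:repair}.

\subsection{Implementation and Correctness}

The old depths need not be copied: for an unsettled vertex $y$, the difference $\dold(y)-\dold(z)$ is its depth in the tree of $z$. The neighbors of $z$ are marked during the call.

Groups are not physically moved out of $\Gamma$. One bundle holds both the frontier, whose tails are in the tree of $z$, and the largest group formed so far in the step, whose tails are in the tree of $t$. In a pivot, before linking $A$, we count the tails in $A$ and in the tree of $t$. We unstore the smaller of these two sets of edges, and store it as loose edges after the link. So line~\ref{ln:keep} is carried out along the way, with no work per edge of the surviving group. At the end, one operation decreases the slacks of that group by the amount by which the depths of its tails have grown.

\lmaRepair*

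\begin{proof}
At the start of each iteration, $\Gamma$ consists of all edges of $H$ between settled and unsettled vertices, and all non-tree edges between two unsettled vertices are loose. Lines~\ref{ln:reuse}--\ref{ln:first} establish this, and both kinds of iteration preserve it.

Let $\Delta$ be the slack of the edge most recently removed in line~\ref{ln:min}, with $\Delta=0$ initially. Put $\pi(y)=d(y)$ for settled $y$ and $\pi(y)=\dold(y)+\Delta$ for unsettled $y$. We claim that throughout the call
\begin{equation}\label{eq:lip}
|\pi(a)-\pi(b)|\le w(e)\qquad\text{for every edge $e=(a,b)$ of $H-z$.}
\end{equation}
Initially $\pi=\dold$, so this holds. For a frontier edge $e=(u,v)$, the inequality $\pi(u)\le w(e)+\pi(v)$ is equivalent to $\Delta\le\sigma(e)$. Hence setting $\Delta$ to the minimum slack does not decrease $\Delta$ and preserves~\eqref{eq:lip}. A pivot gives each $y\in A$ the depth $\dold(y)+\Delta$, so it does not change $\pi$. An edge made by a contraction satisfies~\eqref{eq:lip} by the triangle inequality. This proves the claim. We also see that $d(y)\le\dold(y)+\Delta$ for all settled $y$. Likewise, $\dold$ changes by at most $w(e)$ along any edge $e$ of the current graph $H$.

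Since $\pi(t)=0$, the value $\pi(y)$ is a lower bound on the distance from $y$ to $t$ in $H-z$. For settled $y$ it is the length of the root path. So the final tree is a shortest path tree of $H-z$.

Next we check that no solution is lost. Suppose that $\Scan$ deletes $e=(u,v)$, where $u$ is unsettled. A $z$-$t$ path that traverses $e$ from $u$ to $v$ has length at least
\[
\dold(u)-\dold(z)+w(e)+d(v).
\]
One that traverses $e$ from $v$ to $u$ has length at least $\dold(v)-\dold(z)+w(e)+\dold(u)+\Delta$, which is no smaller. Adding $w(Q)$ to the displayed quantity gives the length of the witness, which exceeds $L$. So no solution uses $e$.

In a contraction, $A$ contains neither $z$ nor $t$, and the only edges leaving $A$ are $e$ and $e'$, both incident to $u$. A solution that meets $A$ therefore uses $e$ and $e'$ consecutively and meets $A$ only in $u$. Finally, the vertices that remain unsettled cannot reach $t$ in $H-z$.

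Every non-tree edge of the final graph $H-z$ either never entered the frontier and is still stored, or ended in a group. The heads of a group were settled before its root, so they are not descendants of the root. Thus the new bundle is at rest. The other bundles that survive have no endpoint in $S$ and stay at rest. A bundle keeps its size until it is reused or dissolved. By line~\ref{ln:evict}, each bundle is more than twice as large as any younger one, so there are at most $\log m+1$ bundles.
\end{proof}

\subsection{Counting Witnesses}

Fix a run. Let $Q_j$, $z_j$, and $S_j$ be the values of $Q$, $z$, and $S$ in step $j$. In the analysis, a group is a fixed set of edges, each with the witness it had when the group was formed, however these edges are stored later.

An edge \emph{enters} in step $j$ if it is accepted by \Scan, or if it belongs to the bundle reused in line~\ref{ln:reuse} and is not a tip edge. We use three facts.

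\begin{description}
\item[(W1)] \emph{The witness of an entering edge is a solution.} For an accepted edge this is tested. Consider a reused bundle. It has survived line~\ref{ln:touch} in every step since it was formed, so the root paths of its endpoints have not changed. By the choice of its label, the witness of each of its edges has the same length as when the bundle was formed. Induction on the step, together with (W3), gives the claim.

\item[(W2)] \emph{Edges entering in the same step have distinct witnesses.} With respect to the graph and tree at the start of the step, an entering edge is the first non-tree edge of its witness after the tip. Note also that a witness continues from the tip along a tree edge to a child.

\item[(W3)] \emph{Each entering edge starts a chain of frontier edges with the same witness, and these chains partition the frontier edges of the step.} Indeed, when $e$ is removed in line~\ref{ln:min} and $p\neq z$, it is succeeded by $e'$ or by the concatenated edge, and the successor has the same witness. A chain ends either in a group or with a pivot in which $p=z$. In particular, the total size of the groups formed in a step is at most the number of entering edges.
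\end{description}

For a group $g$ with root $\rho$ formed in step $i$, let $Q_g$ be $Q_i$ followed by the path from $z_i$ down to $\rho$ in the tree at the start of step $i$. It is a prefix of the witnesses of all edges of $g$. We say that $g$ is \emph{pending} in step $j\ge i$ if $Q_j$ is a proper prefix of $Q_g$, and \emph{resumed} in step $j$ if $Q_j=Q_g$. In both cases $g$ is pending in steps $i,\dots,j-1$.

\begin{lemma}\label{lma:frozen}
Let $g$ be a group with root $\rho$ formed in step $i$.
\begin{enumerate}
\item If $g$ is pending in step $j>i$, then $z_j\in S_i$, and $S_j$ contains neither $\rho$ nor an endpoint of an edge of $g$.
\item If $g$ is resumed in step $j$, then each of its edges is a tip edge or enters in step $j$ with its old witness. No other group is resumed in step $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the set of vertices on the root paths of the endpoints of the edges of $g$, just after the pivot that formed $g$. It contains $\rho$. At that moment all vertices of $R$ are settled, and no vertex of $Q_g$ other than $\rho$ is. If $g$ is pending in step $j>i$, then $z_j$ lies on $Q_g$ strictly between $z_i$ and $\rho$. So $z_j\in S_i$ and $z_j\notin R$. By induction on $j$, the root paths of the vertices of $R$ are unchanged at the start of step $j$, and so $R$ is closed under taking ancestors. Hence $S_j\cap R=\emptyset$, and step $j$ leaves these root paths and the edges of $g$ intact. This proves the first item.

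If $g$ is resumed in step $j$, then $z_j=\rho$, and all edges of $g$ leave $S_j$. Those that are not tip edges have their old witnesses, which are solutions. If $g$ is still a bundle, its label is $(z_j,w(Q_j))$ and it is reused. Otherwise these edges are loose, because they have not been in a frontier since step $i$, and they are accepted in line~\ref{ln:first}.

Two groups resumed in the same step would have the same root, so they would have been formed in different steps $i<i'$. The older one would be pending in step $i'$ with its root in $S_{i'}$, contrary to the first item.
\end{proof}

Call an entering edge \emph{inherited} if it belongs to the group resumed in that step, and \emph{new} otherwise. Let $N_j$ be the number of new edges in step $j$, and let $N=\sum_j N_j$.

\begin{lemma}\label{lma:new}
In a run with excess $x$ that starts with $m_H$ edges, $N\le m_H+x$.
\end{lemma}

\begin{proof}
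We prove two statements by induction on $j$. First, a solution that was a witness before step $j$ is not the witness of a new edge in step $j$. Second, after \Repair{} in step $j$, every solution $P$ that has $Q_j$ as a prefix and has been a witness so far satisfies one of the following:
\begin{itemize}
\item[(a)] $P$ is the witness of an edge of a group that is pending in step $j$;
\item[(b)] $P$ consists of $Q_j$, one tip edge, and a root path.
\end{itemize}

By (W3), every witness of step $j$ satisfies (a) or (b). Now let $P$ have been a witness before step $j$. If $Q_j$ is not a prefix of $P$, there is nothing to prove. Otherwise $P$ satisfied (a) or (b) in step $j-1$.

If it satisfied (b), then $P$ is $Q_j$ followed by the root path of $z_j$ at the start of step $j$. It continues from $z_j$ to the parent, so by (W2) it is not a witness in step $j$. The root path of the parent does not change, so (b) holds again.

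Suppose that it satisfied (a), for an edge $e$ of a group $g$. Both $Q_j$ and $Q_g$ are prefixes of $P$. The root of $g$ is still a vertex of $H$ after step $j-1$, so it is not interior to the edge appended in that step. Hence $g$ is pending or resumed in step $j$.
\begin{itemize}
\item If $g$ is pending, (a) holds again. By Lemma~\ref{lma:frozen}, $e$ is a non-tree edge with no endpoint in $S_j$. In the graph at the start of step $j$, every edge of a witness of that step is a tree edge or has an endpoint in $S_j$. Since $P$ contains $e$, it is not a witness in step $j$.
\item If $g$ is resumed and $e$ is a tip edge, then (b) holds, because the head of $e$ is outside $S_j$. As $e$ is a non-tree edge, $P$ is not a witness in step $j$.
\item If $g$ is resumed and $e$ is not a tip edge, then $e$ is inherited and has witness $P$. By (W2), no new edge has witness $P$.
\end{itemize}
This completes the induction.

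By the first statement, (W1), and (W2), the $N$ new edges have distinct solutions as witnesses. At most $x$ of these lie outside a largest class $C$. It remains to show that at most $m_H$ lie in $C$. This is clear if $C$ is a singleton. Otherwise $C$ is split off in some step $j$. Its members have prefix $Q_j$ but not $Q_{j+1}$, so they are not witnesses after step $j$. Those that have been witnesses satisfy (a) or (b) in step $j$. A path of type (b) is determined by a tip edge. A path of type (a) is determined by an edge of $H-z_j$, because by Lemma~\ref{lma:frozen} an edge lies in at most one pending group. The graph has at most $m_H$ edges, and the bound follows.
\end{proof}

\subsection{Running Time}

\lmaCost*

\begin{proof}
Let $Z$ be the number of accepting scans in the run. We first show that $O(m_H\log n+Z)$ operations suffice.

There are at most $m_H$ steps, and each inspects $O(\log n)$ bundles. A contraction reduces the number of edges, so at most $2m_H$ edges ever exist in the run. Contractions, deletions, rejecting scans, and the handling of tip edges therefore take $O(m_H)$ operations in total. Apart from successors, which replace the edge just removed, an edge is put into a bundle only by an accepting scan. So all dissolving takes $O(Z)$ operations. In every pivot, $A$ contains a neighbor of $z$, or an edge is scanned, or a group is formed. All groups but one per step are dissolved within the step. Hence there are $O(m_H+Z)$ pivots, which proves the bound.

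By Lemma~\ref{lma:new}, it now suffices to show $Z=O(N\log n)$. An accepted edge is either new, or inherited from a group that is no longer a bundle when it is resumed. By Lemma~\ref{lma:frozen}, lines~\ref{ln:reuse} and~\ref{ln:touch} do not affect a pending group. So such a group was dissolved in line~\ref{ln:keep} or in line~\ref{ln:evict}. Each group is resumed at most once, and we bound the total size of the groups of either kind.

\smallskip\noindent\emph{Groups dissolved in line~\ref{ln:keep}.}
Let $D_j$ be their total size in step $j$. Let $\Phi$ be the sum of $|g|\log|g|$ over the groups that have been formed and not yet resumed. Let $a$ be the size of the group resumed in step $j$, or $0$ if there is none. By (W3), the groups formed in step $j$ have total size at most $a+N_j\le 2m$. Each of them except the largest has size at most $(a+N_j)/2$. With the convention $0\log 0=0$, step $j$ increases $\Phi$ by at most
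\[
(a+N_j)\log(a+N_j)-D_j-a\log a\ \le\ O(N_j\log n)-D_j .
\]
Since $\Phi$ starts at $0$ and stays nonnegative, $\sum_j D_j=O(N\log n)$.

\smallskip\noindent\emph{Groups dissolved in line~\ref{ln:evict} and resumed later.}
Let $g$ be such a group, formed in step $i$ and dissolved in step $j>i$ because of a group $g'$ with $|g|\le 2|g'|$. Then $g$ is pending in steps $i,\dots,j$.

No group formed before step $i$ is resumed in a step $l$ with $i<l\le j$. Such a group would be pending in step $i$, so its root $z_l$ would be outside $S_i$. But $z_l\in S_i$ by Lemma~\ref{lma:frozen} applied to $g$.

For $i\le l\le j$, let $M_l$ be the total size of the groups other than $g$ that are formed in steps $i,\dots,l$ and not resumed by step $l$. Then $M_i=D_i$. By the previous paragraph and (W3), $M_l\le M_{l-1}+N_l$. Since $|g'|\le M_j$, we obtain
\[
|g|\ \le\ 2\Bigl(D_i+\sum_{l=i+1}^{j}N_l\Bigr).
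\]
Sum this over all such groups $g$. Each $D_i$ occurs at most once. Each $N_l$ occurs only for groups that are bundles at the start of step $l$, hence $O(\log n)$ times. The sum is $O(N\log n)$, as required.
\end{proof}

\section{Proof of Lemma~\ref{lma:extract}}

In this section $T$ is the tree of $H-z$, ``non-tree edge'' refers to $H-z$, and line numbers refer to Algorithm~\ref{alg:extract}.

An entry pushed while $c$ is processed has priority at least $F(c)-2d(c)$. In line~\ref{ln:ear} this follows from $\kappa(e)\ge 2d(a)$, and in line~\ref{ln:jump} from $d(c')\le d(c)$. Hence entries are popped in nondecreasing order of priority, and $F(c)$ is the least $F$ over all entries $(c,F)$ that are ever pushed. Every entry has $F\le L$.

We first show that each selected edge contributes a solution of its own.

\begin{lemma}\label{lma:sound}
$|\Sol(B')|\ge r$.
\end{lemma}

\begin{proof}
We show by induction that, when an entry $(c,F)$ is pushed, some $P\in\Sol(B')$ passes through $c$, has length at most $F$, and uses no non-tree edge that is still unselected. For an initial entry, take $Q$, the tip edge, and the root path.

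Let $P$ be such a path for the entry $(c,F)$ being processed. Consider line~\ref{ln:jump}, and assume that $c'$ is not on $P$. On the root path of $c$, let $a^*$ be the last vertex of $P$ before $c'$, and $b^*$ the first vertex of $P$ after $c'$. Replace $P[a^*,b^*]$ by the tree path between $a^*$ and $b^*$. That path is a shortest path of $H-z$ and is internally disjoint from $P$. The result is a path through $c'$ that is no longer than $P$.

Consider line~\ref{ln:ear}, with $e=(a,b)$, $a\in T_c$, and $b\notin T_c$. The edge $e$ is not on $P$. Let $a^*$ and $b^*$ be the first vertices of $P$ on the root paths of $a$ and $b$. The tree path from $a$ to $a^*$ lies in $T_c$, because $c$ is on $P$, and the root path of $b$ avoids $T_c$. So these two tree paths and $e$ form an $a^*$-$b^*$ path that is internally disjoint from $P$. Substitute it for $P[a^*,b^*]$. The length changes by
\[
\kappa(e)-d(a^*)-d(b^*)-w(P[a^*,b^*])\ \le\ \kappa(e)-2d(a^*)\ \le\ \kappa(e)-2d(c).
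\]
The resulting path $P_e$ serves for both entries, which completes the induction.

Among the non-tree edges of $P_e$, the edge $e$ is the last to be selected, so the paths $P_e$ are distinct. The $|B'|$ initial paths have no non-tree edge. Together these are $r$ solutions.
\end{proof}

Next we show that no needed edge is missed. Let $f(c)$ be the minimum of $F(c_0)$ over the processed vertices $c_0\in T_c$, or $\infty$ if there is none. The value of $f$ at a parent is at most its value at a child. For distinct vertices $a,b$ of $H-z$, put
\[
\Lambda(a,b)=\min\{f(c)-2d(c) : T_c\text{ contains exactly one of }a,b\}.
\]

\begin{lemma}\label{lma:relax}
Let $e=(a,b)$ be an edge of $H-z$ with $\kappa(e)+\Lambda(a,b)\le L$. Then $e$ is a tree edge or is selected, and $f(a),f(b)\le\kappa(e)+\Lambda(a,b)$.
\end{lemma}

\begin{proof}
If $e$ is a tree edge with child $a$, then $\kappa(e)=2d(a)$ and $\kappa(e)+\Lambda(a,b)=f(a)\ge f(b)$.

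Otherwise let $c$ attain $\Lambda(a,b)$. Among the processed vertices $c_0\in T_c$ with $F(c_0)=f(c)$, choose one with the fewest tree edges to $c$. The edge $e$ leaves $T_c$, and $\kappa(e)-2d(c)\le L-F(c_0)$. If $e$ were still stored after $c_0$ is processed, the last \Find{} would have returned a vertex $c'\neq c_0$ on the tree path from $c_0$ to $c$. Then $F(c')\le F(c_0)$, contrary to the choice of $c_0$.

So $e$ is selected at a vertex $c_1$ that is processed no later than $c_0$. Both endpoints of $e$ then receive an entry of value
\[
\kappa(e)+F(c_1)-2d(c_1)\ \le\ \kappa(e)+F(c_0)-2d(c_0)\ \le\ \kappa(e)+\Lambda(a,b).\qedhere
\]
\end{proof}

\begin{lemma}\label{lma:complete}
Every non-tree edge of a path $P\in\Sol(B')$ is selected.
\end{lemma}

\begin{proof}
Let $P'$ be the part of $P$ in $H-z$, and let $q$ be the tip edge of $P$. We claim that any two distinct vertices $a,b$ of $P'$, in either order, satisfy
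\begin{equation}\label{eq:link}
d(a)+d(b)+\Lambda(a,b)\ \le\ w(P)-w(P[a,b]).
\end{equation}
For the endpoints of an edge $e$ of $P'$ this says $\kappa(e)+\Lambda(a,b)\le w(P)\le L$, and Lemma~\ref{lma:relax} finishes the proof.

We prove~\eqref{eq:link} by downward induction on the number of edges of $P[a,b]$. By symmetry assume $b\notin T_a$. Then $a\ne t$, and $\Lambda(a,b)\le f(a)-2d(a)$. So~\eqref{eq:link} follows whenever
\begin{equation}\label{eq:enough}
f(a)\ \le\ w(P)-w(P[a,b])+d(a)-d(b).
\end{equation}
If $a$ is the first vertex of $P'$, then $f(a)\le w(Q)+w(q)+d(a)$ and $w(P)-w(P[a,b])\ge w(Q)+w(q)+d(b)$. This gives~\eqref{eq:enough}, and covers the base of the induction.

Otherwise $P'$ has an edge $e=(a,a')$ outside $P[a,b]$. By the induction hypothesis,
\begin{equation}\label{eq:hyp}
d(a')+w(e)+d(b)+\Lambda(a',b)\ \le\ w(P)-w(P[a,b]).
\end{equation}
If $\Lambda(a,b)\le\Lambda(a',b)$, then~\eqref{eq:link} follows from~\eqref{eq:hyp} and $d(a)\le d(a')+w(e)$. If not, a subtree attaining $\Lambda(a',b)$ does not separate $a$ from $b$, so it separates $a'$ from $a$. Thus $\Lambda(a,a')\le\Lambda(a',b)$, and~\eqref{eq:hyp} gives
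\[
\kappa(e)+\Lambda(a,a')\ \le\ w(P)-w(P[a,b])+d(a)-d(b)\ \le\ w(P)\ \le\ L.
\]
Lemma~\ref{lma:relax} applied to $e$ now gives~\eqref{eq:enough}.
\end{proof}

\lmaExtract*

\begin{proof}
The bound on $r$ is Lemma~\ref{lma:sound}. We have $|Y^*|\le 2|Y|=O(r)$. The shortcut edges stand for internally disjoint paths whose union is the union of the root paths of $Y$. So $(Q,H_{B'})$ is an instance with $O(r)$ edges, and its solutions belong to $\Sol(B')$. Conversely, let $P\in\Sol(B')$. By Lemma~\ref{lma:complete}, its non-tree edges are selected. Each maximal subpath of $P$ made of tree edges therefore joins two vertices of $Y$, and lies in the union of their root paths. Hence $P$ is a solution of $(Q,H_{B'})$.

To build the graph, sort $Y$ in preorder and add the lowest common ancestors of consecutive vertices, which gives $Y^*$. After sorting again, the nearest proper ancestor in $Y^*$ of each vertex is its lowest common ancestor with its predecessor. This takes $O(r\log n)$ operations.

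For the cost of the search, we show that every vertex receiving an entry is in $Y^*$. This is clear except in line~\ref{ln:jump}, where $c\in Y^*$ by induction. Let $a$ be the endpoint of $e$ in $T_{c'}$, and let $c''$ be the child of $c'$ with $c\in T_{c''}$. If $a$ were in $T_{c''}$, then $e$ would leave $T_{c''}$ with $\kappa(e)-2d(c'')\le L-F$, and \Find{} would not have returned $c'$. So $c'$ is the lowest common ancestor of $a$ and $c$. Since $F(c')\le F$, the edge $e$ is selected by the time $c'$ has been processed. Thus $a\in Y$ and $c'\in Y^*$.

Hence $O(r)$ vertices are processed. Each edge of $B'$, each selected edge, and each processed vertex accounts for $\Theta(1)$ operations and queue accesses.
\end{proof}

\section{Proof of Lemma~\ref{lma:store}}

We use two standard representations of a rooted forest under links and cuts. Euler tour trees~\cite{HK99} keep a preorder in a balanced search tree. They support preorder comparisons, and sums and minima over subtrees, in $O(\log n)$ time. Link-cut trees~\cite{SlT83} partition the forest into \emph{solid paths}, each kept in a search tree. They can \emph{expose} a vertex $c$, that is, make the path from $c$ to its root a solid path, with an amortized $O(\log n)$ splits and joins. They support depths, lowest common ancestors, and path maxima. We need one further query.

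\begin{lemma}\label{lma:marker}
Consider a rooted forest with edge lengths in $[0,\infty]$, and polynomially many \emph{markers}, each placed at a vertex and having a key. The \emph{value} of a marker at an ancestor $c$ of its vertex is its key plus the length of the path to $c$. In $O(\log^2 n)$ amortized time one can link, cut, insert or delete a marker, or find a marker of least value at a root. In the same time, given $c$ and $\tau$, one can find the nearest ancestor of $c$ at which some marker has value at most $\tau$, with a marker of least value there.
\end{lemma}

\begin{proof}
Use link-cut trees. Let $\mu(v)$ be the least value of a marker at $v$. Each vertex $v$ keeps a search tree containing the keys of its own markers and, for each child $v'$ not on its solid path, $\mu(v')$ plus the length of the edge $(v',v)$. Let $\nu(v)$ be the minimum in this search tree.

Each node in the search tree of a solid path represents a segment. It stores the length of the segment, the minimum of $\nu$ on it, and the minimum over its vertices $v$ of $\nu(v)$ plus the distance from $v$ to the top of the segment. These fields can be computed from those of the children in constant time. For a whole solid path, the last field is $\mu$ at its top. So each split or join takes $O(\log n)$ time, including the update of $\nu$ at one vertex. A marker is inserted or deleted after exposing its vertex.

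For a query, expose $c$. Since lengths are nonnegative, the nearest ancestor with $\mu\le\tau$ is the nearest ancestor with $\nu\le\tau$, and $\mu=\nu$ there. One descent in the search tree finds it.
\end{proof}

\lmaStore*

\begin{proof}
We keep $O(\log n)$ copies of the forest and apply every link and cut to all of them. Items 1 and 4 are provided by the standard representations, with one additive offset per bundle. The copies assigned to a bundle are reused once it is empty. Each marker belongs to a stored edge, and ties are broken by a fixed order on the edges.

\smallskip\noindent\emph{Loose edges.}
Give each vertex an independent rank $\min\{\xi,\lceil\log n\rceil\}$, where $\Pr[\xi=i]=2^{-i}$ for $i\ge1$. For each rank $i$, keep a copy of the structure of Lemma~\ref{lma:marker}. In copy $i$, the parent edge of a vertex of rank at least $i$ has length $\infty$, and every other edge has twice its weight.

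A loose edge $e=(a,b)$ leaves the subtree of $c$ exactly when $c$ lies on one of the two upward paths from $a$ and $b$ that stop just before their lowest common ancestor. Treat each of these paths as follows. Let $y$ be its lowest vertex and $i$ the largest rank on it. Place a marker at $y$ in copy $i$ with key $\kappa(e)-2d(y)$, where depths are taken in the tree containing $e$. This marker has value $\kappa(e)-2d(c)$ at the vertices $c$ from $y$ up to the first vertex of rank $i$, and value $\infty$ above. Remove these vertices from the path and repeat.

While $e$ is loose, the tree path between its endpoints is not cut, and all depths on it change by the same amount. So the markers stay correct. Item 3, and \Find{} restricted to loose edges, are answered by one query in each copy; for item 3 we ask for any finite value. We return an edge of least value at the vertex found, so the answer does not depend on the ranks.

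The number of markers for a path is the number of its vertices whose rank is at least the rank of every vertex above them on the path. A vertex with $h$ vertices above it has this property with probability at most
\[
\frac{2}{n}+\sum_{i\ge1}2^{-i}(1-2^{-i})^{h}=O\Bigl(\frac1{h+1}\Bigr).
\]
Hence a loose edge has $O(\log n)$ markers in expectation.

\smallskip\noindent\emph{Bundles.}
Each bundle has two more copies, in which every edge has twice its weight. An edge $e=(u,v)$ of the bundle has a marker with key $\sigma(e)$ at $u$ in the \emph{tail copy}, and a marker with key $2w(e)-\sigma(e)$ at $v$ in the \emph{head copy}. Keys are stored relative to the offset of the bundle. When the bundle is at rest, either marker has value $\kappa(e)-2d(c')$ at every ancestor $c'$ of its vertex.

Let $\rho$ be the root of the bundle. We answer $\Find(c,\tau)$ for its edges as follows.
\begin{itemize}
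\item Suppose $c\in T_\rho$. For $c'\in T_\rho$, an edge leaves $T_{c'}$ exactly when its tail is in $T_{c'}$. An edge that qualifies at a proper ancestor of $\rho$ also qualifies at $\rho$. So we query the tail copy and accept the answer if its vertex is in $T_\rho$.
\item Suppose $c\notin T_\rho$, and let $a$ be the lowest common ancestor of $c$ and $\rho$. For an ancestor $c'$ of $c$ strictly below $a$, an edge leaves $T_{c'}$ exactly when its head is in $T_{c'}$. So we query the head copy and accept the answer if its vertex is strictly below $a$.

Failing that, only ancestors $c'$ of $a$ remain. An edge leaves such a subtree exactly when its head is outside it, so an edge that qualifies at $c'$ also qualifies at $a$. If $a=t$, no edge qualifies. Otherwise we temporarily cut $a$ from its parent in the head copy and find a marker of least value at $t$. Its edge minimizes $\kappa(e)$ among those with head outside $T_a$, and we test whether $\kappa(e)-2d(a)\le\tau$.
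\end{itemize}
\Find{} returns the nearest of the $O(\log n)$ candidate answers. Every operation makes $O(\log n)$ calls to the structures of Lemma~\ref{lma:marker} in expectation, which gives the time bound.
\end{proof}

\section{Omitted Proof in Section~\ref{sec:whole}}\label{app:main}

\thmMain*

\begin{proof}
Let $R$ be the least power of two that is at least $4mk^2$. Choose $\eta(e)\in\{1,\dots,R\}$ uniformly and independently for each edge, and put $w'(e)=nR\cdot w(e)+\eta(e)$. A path has fewer than $n$ edges, so $w(P)<w(P')$ implies $w'(P)<w'(P')$. It therefore suffices to solve the problem for $w'$. All lengths below refer to $w'$. They are integers bounded by $L_{\max}=n(nRW+R)$, and $\log L_{\max}=O(J)$.

Call $\eta$ \emph{bad} if two distinct $s$-$t$ paths have the same length $\ell$ and fewer than $k$ paths are shorter than $\ell$. In that case some edge $e$ lies on exactly one of the two paths. Fix $\eta$ on all edges other than $e$. The numbers $w'(P)-\eta(e)$ for the paths containing $e$ are then fixed, and so are the lengths of the paths avoiding $e$. The number $\ell-\eta(e)$ is among the $k$ smallest of the first kind, and $\ell$ is among the $k$ smallest of the second kind. This leaves at most $k^2$ values for $\eta(e)$. By a union bound over $e$, the choice is bad with probability at most $mk^2/R\le1/4$.

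Let $L^*$ be the length of the $k$-th shortest path, or $L_{\max}$ if there are fewer than $k$ paths. If $\eta$ is not bad, every threshold $L\le L^*$ has at most $k$ solutions. Let $\theta=O((m+k\log k)\log^4 n)$ bound the expected time of Theorem~\ref{thm:threshold} for at most $k$ solutions. A threshold with no solution is recognized by Dijkstra's algorithm within this time.

We perform a binary search over the integers in $[0,L_{\max}]$, with at most $J'=O(J)$ probes. To probe $L$, make $\lceil\log(4J')\rceil$ independent attempts to list all solutions, aborting each after time $2\theta$.
\begin{itemize}
\item If an attempt finishes with at least $k$ paths, or finishes with $L=L_{\max}$, we select and sort the $k$ shortest of its paths (all of them, if there are fewer) and stop.
\item If an attempt finishes otherwise, we continue with the larger thresholds.
\item If all attempts are aborted, we continue with the smaller thresholds.
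\end{itemize}
If the range becomes empty, we restart with a new $\eta$.

A finished attempt lists all paths of length at most $L$, so the output is always correct. Suppose that $\eta$ is not bad. By Markov's inequality, an attempt with $L\le L^*$ is aborted with probability at most $1/2$. So with probability at least $3/4$, every probe with $L\le L^*$ has a finished attempt. In that event, a probe with $L<L^*$ moves up, a probe with $L>L^*$ stops or moves down, and a probe with $L=L^*$ stops. Thus $L^*$ stays in the range until the algorithm stops.

Each search succeeds with probability at least $1/2$ and takes $O(\theta J\log J)$ time. The expected number of searches is at most two, and the theorem follows.
\end{proof}

\end{document}
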